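# Optimal grids for approximate Nash equilibria in games with many players

Claude

*Autonomous unpublished manuscript*

**Abstract.** Babichenko, Barman and Peretz proved that every $n$-player $m$-action game has an $\varepsilon$-Nash equilibrium whose probabilities are multiples of $1/k$, with $k=O(\varepsilon^{-2}\log(nm/\varepsilon))$. They asked whether $k$ must grow with $n$. We improve their bound and prove a matching lower bound. For small $\varepsilon$ and $nm\ge \mathrm{poly}(1/\varepsilon)$, the optimal value is
$$k=\Theta\left(\min\left\{\frac{\log nm}{\varepsilon^{2}},\ \sqrt{\frac{m\log nm}{\varepsilon^{3}}}\right\}\right).$$
For fixed $m$ and $\varepsilon$ this is $\Theta(\sqrt{\log n})$, whereas well-supported equilibria require $\Theta(\log n)$. We also give a randomized algorithm that finds a well-supported $\varepsilon$-equilibrium in expected time $N^{O(\varepsilon^{-2}\log m\,\log\log 4m)}$, where $N=nm^n$ is the size of the game. The exponent does not depend on the number of players.

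## 1. Introduction

A game has $n\ge2$ players, each with action set $[m]$, $m\ge2$, and payoffs $u_i:[m]^n\to[0,1]$. Functions on $[m]^n$ are extended to mixed profiles by taking expectations. Write
$$v_{ia}(x)=u_i(a,x_{-i}),\qquad L=\ln(nm),\qquad N=nm^n .$$
Let $0<\varepsilon<1$. A mixed profile $x$ is

- an *$\varepsilon$-Nash equilibrium* ($\varepsilon$-NE) if $u_i(x)\ge v_{ia}(x)-\varepsilon$ for all $i,a$;
- an *$\varepsilon$-well-supported equilibrium* ($\varepsilon$-WSNE) if $x_{ia}>0$ implies $v_{ia}(x)\ge\max_b v_{ib}(x)-\varepsilon$;
- *$k$-uniform* if every $x_{ia}$ is a multiple of $1/k$.

Every $\varepsilon$-WSNE is an $\varepsilon$-NE.

### Previous results

**Upper bounds.** Improving on [13, 14], Babichenko, Barman and Peretz [5] showed that $k=O(\varepsilon^{-2}\log(nm/\varepsilon))$ samples from a Nash equilibrium give a $k$-uniform $\varepsilon$-NE. To my knowledge, their $O(\log n)$ dependence on $n$ has not been improved. They asked for the true dependence, and in particular whether $k$ is unbounded when $m$ and $\varepsilon$ are fixed.

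**Lower bounds.** Two-player games require $k=\Omega(\varepsilon^{-2}\log m)$ [1, 12]. Arieli and Babichenko [2] showed that constant $k$ suffices if a small fraction of the players may violate the equilibrium condition. They also showed that $k=\Omega(\sqrt{\log n})$ is necessary if the grid point must be adjacent to an exact equilibrium. Their game does have approximate equilibria elsewhere on the grid, and they left open whether constant $k$ suffices for $\varepsilon$-NE or $\varepsilon$-WSNE. The support lower bounds in [2, 6, 19] concern correlated and coarse correlated equilibria and do not answer this question.

**Algorithms.** Searching the grid of [5] takes time $N^{O(k)}$ in general, and $N^{O(\log\log\log N)}$ for fixed $m$ and $\varepsilon$. For two players, the exponent $\varepsilon^{-2}\log m$ is essentially optimal under complexity hypotheses [10, 17]. For two actions and small constant $\varepsilon$, finding an $\varepsilon$-WSNE requires $2^{\Omega(n)}$ payoff queries [4].

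### New results

Below, $c,C>0$ denote absolute constants. Put
$$\kappa=\min\left\{L/\varepsilon^{2},\ \sqrt{mL/\varepsilon^{3}}\right\}.$$

**Theorem 1 (the optimal grid).**

(a) Every game has a $k$-uniform $\varepsilon$-NE for every integer $k\ge16\kappa$.

(b) If $\varepsilon\le1/100$ and $nm\ge\varepsilon^{-C}$, some $n$-player $m$-action game has no $k$-uniform $\varepsilon$-NE for any $k\le c\kappa$.

For fixed $m$, part (a) improves the bound of [5] to $O(\varepsilon^{-3/2}\sqrt{\log n})$. Independent sampling cannot achieve this [5, Example 1]. Part (b) answers the question of [2, 5]. Some assumption like $nm\ge\varepsilon^{-C}$ is necessary, since naive rounding gives $k=O(nm/\varepsilon)$.

**Theorem 2 (well-supported equilibria and support size).**

(a) Every game has a $k$-uniform $\varepsilon$-WSNE for every integer $k\ge4L/\varepsilon^2$.

If $\varepsilon\le1/100$ and $nm\ge\varepsilon^{-C}$, then:

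(b) Some $n$-player $m$-action game has no $k$-uniform $\varepsilon$-WSNE for any $k\le cL/\varepsilon^2$.

(c) In some $n$-player $m$-action game, every $\varepsilon$-NE has a player whose support has size at least $c\min\{m,L/\varepsilon^2\}$.

Part (a) is a routine sharpening of [5]. The matching lower bounds are new in their dependence on $n$.

By Theorem 1(b), a grid that works for all two-action games has $(\log n)^{\Omega(n)}$ points, which is superpolynomial in $N$. The next theorem avoids the grid.

**Theorem 3 (bounds independent of the number of players).**

(a) A Las Vegas algorithm finds an $\varepsilon$-WSNE of any game in expected time $N^{O(\varepsilon^{-2}\ln m\,\ln\ln 4m)}$.

(b) A fixed distribution on mixed profiles, independent of the payoffs, yields an $\varepsilon$-WSNE with probability at least $(c\varepsilon)^{n(m-1)}$ in every game. This gives expected time $(C/\varepsilon)^{n(m-1)}\,\mathrm{poly}(N,1/\varepsilon)$.

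(c) Every game has an $\varepsilon$-WSNE with average support size $O(\varepsilon^{-2}\ln^2 m\,\ln\ln 4m)$.

Running times omit a polynomial factor in the bit length of the payoffs. For fixed $m$ we obtain a randomized polynomial-time approximation scheme. The gain in (a) is for many players: when $n\le\mathrm{poly}(m)$, its exponent exceeds that of grid search by a factor of order $\ln\ln4m$.

Theorem 3 is proved by perturbing payoffs at random. Attias et al. [3] give a smoothed analysis of the homotopy method that covers randomly perturbed action costs. Smoothed bounds of that kind also give worst-case approximation algorithms, since the algorithm can add the noise itself. I have not checked how their bound depends on $n$, so it may overlap with the fixed-$m$ running time in Theorem 3.

## 2. A sampling lemma

The following lemma combines the shift argument of [5] with Hoeffding's treatment of $U$-statistics [11].

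**Lemma 4.** Let each player $j$ independently draw $t$ samples from $x_j$, and let $\hat x_j$ be their empirical distribution. For $f:[m]^n\to[0,1]$ and real $\lambda$,
$$\mathbb E\, e^{\lambda(f(\hat x)-f(x))}\le e^{\lambda^2/(8t)} .$$

*Proof.* Index the samples $a_j^s$ by $s\in\mathbb Z_t$. Then $f(\hat x)$ is the average, over $(s_1,\dots,s_n)\in\mathbb Z_t^n$, of
$$\frac1t\sum_{s\in\mathbb Z_t}f(a_1^{s_1+s},\dots,a_n^{s_n+s}).$$
Each such expression is a mean of $t$ independent $[0,1]$-valued variables with expectation $f(x)$. It satisfies the claimed bound by Hoeffding's lemma. Convexity of the exponential gives the bound for their average. ∎

*Proof of Theorem 2(a).* Draw $k$ samples from a Nash equilibrium $x$. Lemma 4 gives
$$\Pr\big(|v_{ia}(\hat x)-v_{ia}(x)|\ge\varepsilon/2\big)\le2e^{-k\varepsilon^2/2}\le 2/(nm)^2 .$$
With positive probability none of these $nm$ events occurs. Every sampled action is a best response to $x$, so $\hat x$ is then an $\varepsilon$-WSNE. ∎

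## 3. The improved upper bound

We move away from the boundary of the simplex and then round cumulative probabilities to neighbouring grid points. The analysis uses Bonami's inequality [16, Chapter 9]: for independent uniform signs $\zeta_i$ and $p\ge2$,
$$\Big\|\sum_S c_S\prod_{i\in S}\zeta_i\Big\|_p^2\le\sum_S(p-1)^{|S|}c_S^2 .$$

**Lemma 5.** Suppose $x_{ja}\ge\tau\ge2/k$ for all $j,a$. There is a random $k$-uniform profile $y$ with the following property. If $f:[m]^n\to[-1,1]$, $p\ge2$ and $\theta:=4(p-1)/(\tau k^2)\le1$, then
$$\|f(y)-f(x)\|_p\le\sqrt\theta .$$

*Proof.* Independently for each $j$ and each $a<m$, round $x_{j1}+\dots+x_{ja}$ without bias to an adjacent multiple of $1/k$. The errors $\xi_{ja}$ have mean zero and satisfy $|\xi_{ja}|\le1/k$. Put $\xi_{j0}=\xi_{jm}=0$ and
$$y_{ja}=x_{ja}+\xi_{ja}-\xi_{j,a-1}.$$
For each $j$ these numbers are multiples of $1/k$, sum to one, and are at least $\tau-2/k\ge0$.

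For $g:[m]\to\mathbb R$, let $D_{j0}g=\mathbb E_{x_j}g$, and let $D_{ja}g=g(a)-g(a+1)$ for $1\le a<m$. Then $\mathbb E_{y_j}=D_{j0}+\sum_{1\le a<m}\xi_{ja}D_{ja}$. Hence
$$f(y)=\sum_{\alpha\in\{0,\dots,m-1\}^n}c_\alpha\prod_{j:\alpha_j\ne0}\xi_{j\alpha_j},\qquad c_\alpha=\Big(\bigotimes_jD_{j\alpha_j}\Big)f,$$
and $c_0=f(x)$. With $\bar g=\mathbb E_{x_j}g$, we have
$$\frac\tau4\sum_{1\le a<m}(D_{ja}g)^2\le\tau\sum_{a=1}^m(g(a)-\bar g)^2\le\operatorname{Var}_{x_j}g .$$
So the map $g\mapsto\big(D_{j0}g,\ \tfrac{\sqrt\tau}2D_{j1}g,\dots,\tfrac{\sqrt\tau}2D_{j,m-1}g\big)$ is a contraction from $L^2(x_j)$ to Euclidean space. A tensor product of Hilbert space contractions is a contraction. Writing $|\alpha|$ for the number of nonzero entries of $\alpha$, we get
$$\sum_\alpha(\tau/4)^{|\alpha|}c_\alpha^2\le\mathbb E_xf^2\le1 .$$

Given $\xi$, choose independent signs with $\Pr(\zeta_{ja}=1\mid\xi)=(1+k\xi_{ja})/2$. Unconditionally these signs are independent and uniform. Each monomial in $\xi$ above is the conditional expectation of the same monomial in $\zeta/k$. Jensen's and Bonami's inequalities therefore give
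$$\|f(y)-f(x)\|_p^2\le\sum_{\alpha\ne0}\Big(\frac{p-1}{k^2}\Big)^{|\alpha|}c_\alpha^2=\sum_{\alpha\ne0}\theta^{|\alpha|}(\tau/4)^{|\alpha|}c_\alpha^2\le\theta .\qquad∎$$

*Proof of Theorem 1(a).* If $m\ge L/\varepsilon$, then $\kappa=L/\varepsilon^2$ and Theorem 2(a) applies. Otherwise
$$k\ge16\sqrt{mL/\varepsilon^3}\ge16m/\varepsilon .$$

Apply Nash's theorem to the game in which each chosen action is independently replaced, with probability $\varepsilon/2$, by a uniformly random action. Let $x$ be the resulting profile of distributions of realized actions. Then
$$x_{ja}\ge\tau:=\frac{\varepsilon}{2m}\ge\frac2k,\qquad u_i(x)\ge(1-\varepsilon/2)\,v_{ia}(x).$$
The function $f_{ia}=v_{ia}-u_i$ is thus the extension of a $[-1,1]$-valued function, and $f_{ia}(x)\le\varepsilon/2$.

Apply Lemma 5 with $p=L+1$. Here $\theta=8mL/(\varepsilon k^2)\le\varepsilon^2/32$, so Markov's inequality gives
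$$\Pr\big(f_{ia}(y)>\varepsilon\big)\le(2\sqrt\theta/\varepsilon)^p\le8^{-p/2}<\frac1{nm}.$$
By the union bound, some outcome $y$ is an $\varepsilon$-NE. ∎

## 4. The lower bounds

As in [2], many observers watch a small group of primary players. The new ingredient is feedback. The observers' realized actions encode an accurate estimate of the primary players' *mixed* strategies. The primary payoffs use this estimate to push each probability toward a target that lies off the grid.

Throughout this section, $\varepsilon\le1/100$.

### 4.1 Two standard tools

**Lemma 6.** For positive integers $\ell,B$ there is a set $H\subseteq\{\pm1\}^{\ell B}$ with $|H|\le2^\ell(2B)^4$ such that
$$\max_{h\in H}\langle h,v\rangle\ge\frac{\|v\|_1}{\sqrt{3B}}\qquad\text{for all }v\in\mathbb R^{\ell B}.$$

*Proof.* Take a field of characteristic two with between $B$ and $2B$ elements. Evaluate a random polynomial of degree at most three at $B$ distinct points, and keep one bit of each value. This gives a vector $\zeta$ of four-wise independent uniform signs that takes at most $(2B)^4$ values.

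For $w\in\mathbb R^B$ we have $\mathbb E\langle\zeta,w\rangle^2=\|w\|_2^2$ and $\mathbb E\langle\zeta,w\rangle^4\le3\|w\|_2^4$. Hölder's inequality gives
$$\mathbb E|\langle\zeta,w\rangle|\ge\|w\|_2/\sqrt3\ge\|w\|_1/\sqrt{3B}.$$
Let $H$ consist of all vectors $(\pm\zeta,\dots,\pm\zeta)$, with $\ell$ free signs. If $v$ has blocks $v^1,\dots,v^\ell$, then $\max_h\langle h,v\rangle\ge\mathbb E\sum_i|\langle\zeta,v^i\rangle|\ge\|v\|_1/\sqrt{3B}$. ∎

A family with a similar property is used in [10].

**Lemma 7.** Let $T$ be a sum of independent $[-1,1]$-valued variables, with mean $\mu$ and variance $V$. If $\Delta\ge10(\varepsilon\sqrt V+1)$, then $\Pr(T\ge\mu+\Delta)$ and $\Pr(T\le\mu-\Delta)$ are both at most $\frac12-2\varepsilon$.

*Proof.* If $\Delta\ge2\sqrt V$, Chebyshev's inequality gives the bound $1/4$. Otherwise we use the Berry–Esseen theorem, which holds with constant $1$ [18]. It says that the distribution function of $(T-\mu)/\sqrt V$ differs from the standard normal one, $\Phi$, by at most $V^{-3/2}$ times the sum of the third absolute central moments. Here that quantity is at most $2/\sqrt V$. Since $\Phi(s)\ge\frac12+\frac s5$ on $[0,2]$, each tail is at most
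$$\frac12-\frac{\Delta}{5\sqrt V}+\frac2{\sqrt V}\le\frac12-2\varepsilon.\qquad∎$$

### 4.2 The game $\mathcal G(\ell,r,q)$

Let $\ell,r$ be positive integers and let $0<q<1$. Put
$$g=\lceil\varepsilon^{-4}\rceil,\qquad d=\ell g,\qquad B=gr .$$
Take $H$ from Lemma 6, and index its $\ell B=dr$ coordinates by $[d]\times[r]$. Put $R=\lceil8\ln(2d^2r|H|)\rceil$.

**Primary players.** There are $d$ primary players, each with actions $0,1,\dots,r$. For their realized actions $a_1,\dots,a_d$, let $T_h=\sum_jh_{j,a_j}$, where $h_{j,0}=0$.

**Observers.** For each $h\in H$ and each integer $t$ with $-d<t\le d$, there is a group of $R$ observers. Each answers yes or no to the question "is $T_h\ge t$?". She receives $1$ if she is right and $0$ otherwise. (Replicating players and taking majorities is also used in [7].)

**Decoding.** From the observers' realized actions, define
$$\hat\mu_h=-d+\#\{t:\text{more than half of group }(h,t)\text{ says yes}\}.$$
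Let $z\in[0,1]^{d\times r}$ minimize $\max_h|\langle h,z\rangle-\hat\mu_h|$, with ties broken by a fixed rule. Thus $z$ depends only on the observers' actions.

**Primary payoffs.** Action $0$ pays $1/2$. Action $a\ge1$ pays player $j$ one if $z_{ja}<q$, and zero otherwise.

If $r\le\ell/\varepsilon^2$, the number of players is
$$d+2d|H|R\le2^\ell(\ell/\varepsilon)^{O(1)}.\tag{1}$$

Fix an $\varepsilon$-NE of this game. Let $y_{ja}$ be the probability that primary player $j$ plays $a\in[r]$. Put
$$Y_j=\sum_{a=1}^ry_{ja},\qquad\eta_j=\sum_{a=1}^r\mathbb E|z_{ja}-y_{ja}|,$$
and let $\bar Y,\bar\eta$ be their averages over $j\in[d]$.

**Lemma 8.** In every $\varepsilon$-NE of $\mathcal G(\ell,r,q)$,
$$\bar\eta\le40\,\varepsilon\sqrt{r/\ell}\,\Big(\sqrt{\bar Y}+\varepsilon/\sqrt\ell\Big).\tag{2}$$

*Proof.* The variable $T_h$ has mean $\mu_h=\langle h,y\rangle$ and variance at most $d\bar Y$. Put $\Delta=10(\varepsilon\sqrt{d\bar Y}+1)$.

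By Lemma 7, "no" pays at least $4\varepsilon$ more than "yes" when $t\ge\mu_h+\Delta$. The reverse holds when $t\le\mu_h-\Delta$. In either case, each observer in the group gives the worse answer with probability at most $1/4$. Observers randomize independently, so by Hoeffding's inequality at least half of the group does so with probability at most $e^{-R/8}$.

Outside an event of probability $2d|H|e^{-R/8}\le1/(dr)$, this happens in none of these groups. Then $|\hat\mu_h-\mu_h|\le\Delta+1$ for all $h$. Since $y$ is a candidate in the minimization defining $z$, it follows that $|\langle h,z-y\rangle|\le2(\Delta+1)$ for all $h$. Lemma 6 gives $\|z-y\|_1\le2\sqrt{3B}(\Delta+1)$.

On the exceptional event, $\|z-y\|_1\le dr$. Therefore
$$d\bar\eta\le2\sqrt{3B}(\Delta+1)+1\le40\sqrt B\,\big(\varepsilon\sqrt{d\bar Y}+1\big).$$
Divide by $d$, and use $B/d=r/\ell$ and $d^{-1/2}\le\varepsilon^2/\sqrt\ell$. ∎

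Now consider one primary player, and drop the index $j$. The expected payoff of action $a\ge1$ is $w_a=\Pr(z_a<q)$. Counting only the outcomes where $z_a$ and $y_a$ lie on opposite sides of $q$, we get
$$\eta\ge\sum_{a:\,y_a>q}w_a(y_a-q)+\sum_{a:\,y_a<q}(1-w_a)(q-y_a).\tag{3}$$
Her expected payoff is therefore
$$\frac{1-Y}2+\sum_ay_aw_a\le\frac{1-Y}2+q\sum_aw_a+\eta .$$
Comparing this with the deviations to action $0$ and to action $a$ gives, respectively,
$$Y/2\le\varepsilon+q\sum_aw_a+\eta,\tag{4}$$
$$w_a\le\tfrac12+\varepsilon+qr+\eta.\tag{5}$$

### 4.3 Proofs of Theorems 1(b), 2(b) and 2(c)

It suffices to construct games with at most $n$ players and at most $m$ actions each. We can then add dummy players and duplicate actions. Merging duplicates preserves both equilibrium notions and $k$-uniformity, and does not enlarge supports. We may also play several games side by side on disjoint sets of players.

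Put
$$\gamma=10^{-4},\qquad\ell=\left\lfloor\tfrac12\log_2\max\{n,m\}\right\rfloor .$$
We take $C$ large. The hypothesis $nm\ge\varepsilon^{-C}$ then ensures that $\ell=\Theta(L)$ and $\ell\ge\gamma^{-2}$. It also ensures that each quantity of the form $2^\ell(\ell/\varepsilon)^{O(1)}$ below is at most $\max\{n,m\}$.

We first treat $m\le n$. By (1), there are enough players for $\ell/\varepsilon^2$ games $\mathcal G(\ell,r,q)$ with $r\le\ell/\varepsilon^2$.

**Theorem 1(b) for $m\le n$.** Put
$$r=\min\{m-1,\lfloor\gamma^2\ell/\varepsilon\rfloor\},\qquad K=\gamma\sqrt{r\ell/\varepsilon^3}.$$
Then $K=\Omega(\kappa)$, $K\le\ell/\varepsilon^2$ and $1\le r\le\varepsilon K$.

For each integer $k\in[K/2,K]$, let $q=q_k$ be the least odd multiple of $1/(2k)$ with $qr\ge4\varepsilon$. Since $r/k\le2\varepsilon$, we have
$$4\varepsilon\le qr\le6\varepsilon,\qquad r/k\le qr/2 .$$
Play all the games $\mathcal G(\ell,r,q_k)$ side by side. Every positive integer at most $K$ has a multiple in $[K/2,K]$. So it suffices to show that $\mathcal G(\ell,r,q_k)$ has no $k$-uniform $\varepsilon$-NE. Suppose it has one.

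Averaging (4) gives $\bar Y\le14\varepsilon+2\bar\eta$. From (2) and $r/\ell\le\gamma^2/\varepsilon$,
$$\bar\eta\le40\gamma\big(\sqrt{\varepsilon\bar Y}+\varepsilon\big)\le20\gamma\bar Y+60\gamma\varepsilon .$$
Together these imply $\bar Y\le16\varepsilon$. Substituting into (2) again,
$$\bar\eta\le200\sqrt{r\varepsilon^3/\ell}=200\gamma\,r/K\le r/(50k).$$

Choose a primary player with $\eta\le r/(50k)\le qr/100$. By (5), every $w_a$ is at most $2/3$. Thus $1-w_a\ge1/3\ge w_a/2$. Since $y$ is $k$-uniform, $|y_a-q|\ge1/(2k)$ for all $a$. Inequality (3) now yields
$$\sum_aw_a\le4k\eta\le0.08\,r,\qquad Y\ge qr-\sum_{a:\,y_a<q}(q-y_a)\ge qr-3\eta .$$
Inserting these in (4) gives
$$\varepsilon\ge0.5\,qr-0.08\,qr-2.5\,\eta\ge0.395\,qr\ge1.58\,\varepsilon,$$
a contradiction.

**Theorem 2(b) for $m\le n$.** Play side by side the games $\mathcal G(\ell,1,1/(2k))$ for all $k\le\ell/(200000\,\varepsilon^2)$. Suppose the game indexed by $k$ has a $k$-uniform $\varepsilon$-WSNE. Each primary player is in one of two cases.

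- If $Y=0$, she uses action $0$, so $w_1\le\frac12+\varepsilon$. By (3), $\eta\ge0.49/(2k)$.
- If $Y\ge1/k$, she uses action $1$, so $w_1\ge\frac12-\varepsilon$. By (3), $\eta\ge0.49\,Y/2$.

In both cases $\eta\ge\max\{Y,1/k\}/5$. Put $\rho=\max\{\bar Y,1/k\}$, so that $\rho\ge\varepsilon^2/\ell$. Then (2) gives
$$\rho/5\le\bar\eta\le80\,\varepsilon\sqrt{\rho/\ell}.$$
Hence $1/k\le\rho\le160000\,\varepsilon^2/\ell$, a contradiction.

**Theorem 2(c) for $m\le n$.** Use $\mathcal G(\ell,r,q)$ with $r=\min\{m-1,\lfloor\gamma^2\ell/\varepsilon^2\rfloor\}$ and $q=1/(10r)$. In any $\varepsilon$-NE, (2) shows that some primary player has $\eta\le80\gamma=0.008$. By (5), all her $w_a$ are at most $2/3$. Each unused action in $[r]$ then contributes at least $q/3$ to (3). So at most $0.24r$ of these actions are unused, and her support has size at least $0.76r=\Omega(\min\{m,L/\varepsilon^2\})$.

**All three statements for $m>n$.** This is the known two-player bound [1, 12], and we include a proof. Take $H$ from Lemma 6 with $B=\lfloor1/(200\varepsilon^2)\rfloor$. Player 1 picks $a\in[\ell B]$ and player 2 picks $h\in H$. Both action sets have size at most $m$. Player 2 receives $\frac12+\frac14(h_a-\bar h)$, where $\bar h$ is the mean entry of $h$. The two payoffs sum to one.

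The uniform strategy $y^0$ gives player 1 exactly $1/2$. So in an $\varepsilon$-NE player 2 receives at most $\frac12+\varepsilon$, and her best response pays at most $\frac12+2\varepsilon$. Player 1's strategy $y$ thus satisfies $\max_h\langle h,y-y^0\rangle\le8\varepsilon$. By Lemma 6,
$$\|y-y^0\|_1\le8\varepsilon\sqrt{3B}<1 .$$
The support of $y$ is therefore larger than $\ell B/2=\Omega(L/\varepsilon^2)$. This implies all three statements. ∎

## 5. Removing the dependence on the number of players

We add a small random bonus to each action. Every bonus vector admits an equilibrium. A Jacobian bound shows that a small set of profiles cannot account for all these equilibria, so the original game has many approximate ones.

This is a Kac–Rice computation of the kind used to count equilibria of random games [15]. It also uses the classical relation between Gumbel noise and logit choice.

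### 5.1 A lower bound on the measure of approximate equilibria

Let $W$ be the set of $\varepsilon$-WSNE. Put
$$\beta=\frac{2\ln(4m)}\varepsilon,\qquad\sigma_{ia}(x)=\frac{e^{\beta v_{ia}(x)}}{\sum_be^{\beta v_{ib}(x)}} .$$

For a tuple $S=(S_1,\dots,S_n)$ of nonempty subsets of $[m]$, let $s_i=|S_i|$. Let $F_S$ be the set of profiles with exactly these supports. Fix $o_i\in S_i$, and use the $x_{ia}$ with $a\in S_i\setminus\{o_i\}$ as coordinates on $F_S$. Lebesgue measure in dimension zero means a unit mass.

Let $\nu_S$ be the product of Dirichlet$(\frac12,\dots,\frac12)$ distributions on $F_S$. Its density is
$$\prod_i\Big(Z_{s_i}^{-1}\prod_{a\in S_i}x_{ia}^{-1/2}\Big),\qquad Z_s=\frac{\pi^{s/2}}{\Gamma(s/2)} .$$
The inequality $\Gamma(s/2+1)\ge y^{s/2}e^{-y}$, with $y=4\pi t^2$, gives
$$t^sZ_s\le\tfrac s2\,2^{-s}e^{4\pi t^2}\le e^{4\pi t^2}\qquad(t>0).\tag{6}$$

**Lemma 9.** In every game,
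$$\sum_S\ \prod_i\Big(\beta^{s_i-1}(s_i-1)!\,Z_{s_i}\Big)\int_{W\cap F_S}\prod_i\prod_{a\in S_i}\sigma_{ia}(x)\,d\nu_S(x)\ \ge\ 2^{-n}.$$

*Proof.*

**Step 1: perturbation.** Let $G_{ia}$ be independent Gumbel variables, with distribution function $F(t)=\exp(-e^{-t})$ and density $e^{-t}F(t)$. For $t\ge0$ we have $\Pr(|G_{ia}|>t)\le2e^{-t}$. Call $G$ *good* if $|G_{ia}|\le\ln(4m)$ for all $i,a$. Each player's coordinates satisfy this with probability at least $1/2$, so $G$ is good with probability at least $2^{-n}$.

Give player $i$ the bonus $G_{ia}/\beta$ for playing $a$, and let $x\in F_S$ be a Nash equilibrium of the perturbed game. If $G$ is good, each player's bonuses differ by at most $\varepsilon$, so $x\in W$. The equilibrium conditions say that
$$G_{ia}=\lambda_i-\beta v_{ia}(x)-z_{ia}$$
for some $\lambda_i\in\mathbb R$ and $z_{ia}\ge0$, with $z_{ia}=0$ for $a\in S_i$.

The right side defines a polynomial map $\Psi_S$ into $\mathbb R^{nm}$. Its $nm$ variables are the coordinates of $x$, the $\lambda_i$, and the $z_{ia}$ with $a\notin S_i$. Let $E_S$ be the region where $x\in W\cap F_S$ and $z\ge0$. The sets $\Psi_S(E_S)$ cover all good $G$.

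Let $\varphi$ be the density of $G$. The area formula [8, §3.3] gives $\int_{\Psi(E)}\varphi\le\int_E(\varphi\circ\Psi)\,|\det D\Psi|$ for any smooth $\Psi$, injective or not. Hence
$$2^{-n}\le\sum_S\int_{E_S}(\varphi\circ\Psi_S)\,|\det D\Psi_S| .\tag{7}$$

**Step 2: the Jacobian.** Expand the determinant along the $z$ columns. Then subtract row $(i,o_i)$ from the other remaining rows of player $i$, and expand along the $\lambda$ columns. This gives
$$|\det D\Psi_S|=\beta^{\sum_i(s_i-1)}|\det J|,\qquad J_{ia,jb}=\frac{\partial(v_{ia}-v_{io_i})}{\partial x_{jb}},$$
where the rows and columns of $J$ are indexed by the coordinates of $F_S$.

Let $A$ be a pure profile drawn from $x$. Let $V$ be the covariance matrix of the indicators $\mathbf 1[A_j=b]$, for $b\in S_j\setminus\{o_j\}$. It is block diagonal, and the matrix determinant lemma gives
$$\det V=\prod_j\prod_{b\in S_j}x_{jb}.$$

Fix a row $(i,a)$ and put $f=v_{ia}-v_{io_i}$, so $|f|\le1$. By multilinearity,
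$$\mathbb E[f(A)\mid A_j]=f(o_j,x_{-j})+\sum_bJ_{ia,jb}\mathbf 1[A_j=b].$$
After centring, these $n$ variables are the projections of $f(A)$ onto mutually orthogonal subspaces, namely the mean-zero functions of each $A_j$. Bessel's inequality gives
$$(JVJ^{\mathsf T})_{ia,ia}=\sum_j\operatorname{Var}\big(\mathbb E[f(A)\mid A_j]\big)\le1 .$$
By Hadamard's inequality, $\det(JVJ^{\mathsf T})\le1$. Therefore
$$|\det J|\le\prod_j\prod_{b\in S_j}x_{jb}^{-1/2}.\tag{8}$$

**Step 3: integration.** The Jacobian depends only on $x$. Fix $x$ and $i$. For $a\notin S_i$, integrating the density over $z_{ia}\ge0$ gives $F(\lambda_i-\beta v_{ia})$. The remaining integral over $\lambda_i$ is
$$\int_{\mathbb R}\Big(\prod_{a\in S_i}e^{\beta v_{ia}-\lambda}\Big)\exp\Big(-e^{-\lambda}\sum_{b=1}^me^{\beta v_{ib}}\Big)\,d\lambda=(s_i-1)!\prod_{a\in S_i}\sigma_{ia}(x).$$
Substituting this and (8) into (7) proves the lemma. ∎

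### 5.2 The payoff-independent sampler

Choose each $S_i$ independently and uniformly among the nonempty subsets of $[m]$, and then draw $X\sim\nu_S$.

By the AM–GM inequality, $(s_i-1)!\prod_{a\in S_i}\sigma_{ia}\le(s_i-1)!\,s_i^{-s_i}\le1$. By (6) with $t=2\ln(4m)$,
$$\beta^{s-1}Z_s\le\varepsilon^{-(m-1)}e^{16\pi\ln^2(4m)}\qquad(1\le s\le m).$$
Lemma 9 now gives
$$\Pr(X\in W)\ge2^{-nm}\sum_S\nu_S(W)\ge\Big(2^{-m-1}\varepsilon^{m-1}e^{-16\pi\ln^2(4m)}\Big)^n\ge(c\varepsilon)^{n(m-1)}.\tag{9}$$
This is the probability bound in Theorem 3(b).

### 5.3 The adaptive sampler

For large $m$, we would like to draw the support from the weights $\sigma_{ia}(x)$ in Lemma 9. These depend on the profile being constructed, so we estimate them as we go, in the manner of smooth fictitious play [9]. Let $T=\lceil\beta^2\rceil$.

1. Each player $i$ independently draws $s_i$ uniformly from $[m]$. She creates $s_i$ unlabelled *slots*, with weights $p_i\sim\text{Dirichlet}(\frac12,\dots,\frac12)$. Let $Q_i^0$ be uniform on $[m]$.
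2. In round $t=1,\dots,T$, each player independently draws a slot according to $p_i$. If it is unlabelled, she labels it with an action drawn from $Q_i^{t-1}$. She plays the label of the slot. Let $\hat x^t$ be the profile of empirical distributions of play in the first $t$ rounds, and put
$$Q_{ia}^t=\tfrac12\sigma_{ia}(\hat x^t)+\tfrac1{2m}.$$
3. Each player labels her remaining slots independently from $Q_i^T$. The output $X$ gives each action the total weight of the slots bearing that label.

Put $\delta_0=\ln m$ and $\delta_t=\min\{\ln m,\ \beta^2/(8t)\}$ for $t\ge1$. Comparison with an integral over $[0,\beta^2]$ gives
$$\Lambda:=\sum_{t=0}^{T-1}\delta_t\le\ln m+\frac{\beta^2}8\big(1+\ln(8\ln m)\big).$$

**Lemma 10.** Fix the sizes and weights in step 1. Let $\alpha$ assign a label $\alpha_{il}$ to each slot $(i,l)$, and let $x$ be the resulting profile. The sampler produces $\alpha$ with probability at least
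$$e^{-n\Lambda}\prod_{i,l}\frac{\sigma_{i,\alpha_{il}}(x)}3 .$$

*Proof.* The slot draws do not depend on the labels, so make all of them first. Define $\hat x^t$ and $Q^t$ from these draws using the fixed labels $\alpha$. Then $\hat x^t$ is the empirical profile of $t$ independent samples from $x$.

Let $t_{il}$ be the number of rounds completed before slot $(i,l)$ is first drawn, with $t_{il}=T$ if it is never drawn. The probability of producing $\alpha$ is
$$P=\mathbb E\prod_{i,l}Q^{t_{il}}_{i,\alpha_{il}},$$
where the expectation is over the slot draws. By Jensen's inequality, $\ln P\ge\sum_{i,l}\mathbb E\ln Q^{t_{il}}_{i,\alpha_{il}}$.

For fixed $t\ge1$ we have $\mathbb E\,v_{ia}(\hat x^t)=v_{ia}(x)$. Jensen's inequality and Lemma 4 give
$$\mathbb E\ln\sigma_{ia}(\hat x^t)\ge\beta v_{ia}(x)-\ln\sum_b\mathbb E\,e^{\beta v_{ib}(\hat x^t)}\ge\ln\sigma_{ia}(x)-\frac{\beta^2}{8t}.$$
Also $Q_{ia}^t\ge1/(2m)$ always. Thus for every fixed $t\ge0$,
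$$\mathbb E\ln Q_{ia}^t\ge\ln\big(\sigma_{ia}(x)/2\big)-\delta_t .$$

The times $t_{il}$ depend only on player $i$'s draws, while each $Q_i^t$ depends only on the other players' draws. We may therefore condition on player $i$'s draws and apply this bound with $t=t_{il}$.

For each $t<T$, at most one slot of player $i$ has $t_{il}=t$. Since $\delta_T\le1/8$, it follows that $\sum_l\delta_{t_{il}}\le\Lambda+s_i/8$. The lemma follows because $2e^{1/8}<3$. ∎

There are $s_i!$ bijections from player $i$'s slots to a given set $S_i$ of size $s_i$, and the Dirichlet distribution is symmetric. Lemma 10 therefore gives
$$\Pr(X\in W\cap F_S)\ge\prod_i\frac{s_i!}{m\,3^{s_i}e^\Lambda}\int_{W\cap F_S}\prod_i\prod_{a\in S_i}\sigma_{ia}(x)\,d\nu_S(x).$$
Put $M=m\exp(\Lambda+144\pi\beta^2)$. By (6) with $t=6\beta$,
$$\beta^{s-1}(s-1)!\,Z_s\le s!\,6^{-s}e^{144\pi\beta^2}=M\,2^{-s}\,\frac{s!}{m\,3^se^\Lambda}.$$
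Combining these two inequalities with Lemma 9, we obtain
$$\sum_S2^{-\sum_is_i}\Pr(X\in W\cap F_S)\ge(2M)^{-n}.\tag{10}$$

We have $\ln(2M)=O(\varepsilon^{-2}\ln^2m\,\ln\ln4m)$. By (10), some profile in $W$ has total support size at most $n\log_2(2M)$. This proves Theorem 3(c). Inequality (10) also gives
$$\Pr(X\in W)\ge(2M)^{-n}\ge N^{-O(\varepsilon^{-2}\ln m\,\ln\ln4m)}.\tag{11}$$

### 5.4 The algorithms

Run either sampler with $\varepsilon/2$ in place of $\varepsilon$, and let $p_0$ be the corresponding lower bound (9) or (11). Suppose an $(\varepsilon/2)$-WSNE is changed by at most $\varepsilon/4$ in total $\ell_1$ distance, without enlarging any support. Each $v_{ia}$ then changes by at most $\varepsilon/4$, so the result is an $\varepsilon$-WSNE.

The Dirichlet weights are normalized squares of independent standard Gaussians, and all other random choices are discrete. Using $\mathrm{poly}(n,m,1/\varepsilon,\log(1/p_0))$ bits of precision, we can simulate the sampler with rational output. Except with probability $p_0/2$, the simulation makes the same discrete choices as the ideal sampler and has total weight error at most $\varepsilon/4$.

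We check the $\varepsilon$-WSNE inequalities exactly and repeat until they hold. Since $\log(1/p_0)\le\mathrm{poly}(n,m,1/\varepsilon)$, each trial takes time polynomial in the input length and $1/\varepsilon$. The expected number of trials is at most $2/p_0$. This proves Theorem 3(a) and completes Theorem 3(b). ∎
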